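\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tn}[1]{{|\kern-0.25ex|\kern-0.25ex| #1 |\kern-0.25ex|\kern-0.25ex|}}

\begin{document}

\title[Subspaces of UMD Banach spaces]
{UMD Banach spaces contain subsymmetric sequences but need not contain any $\ell^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite dimensional UMD Banach space which contains no copy of any $\ell^r$, and in fact no symmetric basic sequence. Its UMD$_2$ constant can be taken arbitrarily close to $1$. In the opposite direction, we show that every normalized weakly null sequence in a UMD space has a subsymmetric subsequence, so that every infinite dimensional UMD space has a minimal subspace. The construction also yields a UMD space with a symmetric basis and no copy of any $\ell^r$, and arbitrarily large distortions of Hilbert space by norms with UMD$_2$ constant close to $1$.
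\end{abstract}

\maketitle

\section{Introduction}

The analytic content of the UMD property is well understood. By the work of Burkholder \cite{Burk83} and Bourgain \cite{Bour83}, a Banach space $X$ is UMD exactly when the Hilbert transform is bounded on $L^p(\mathbb R;X)$. Yaroslavtsev \cite{Y} showed that the UMD constant $\beta_{p,X}$ is the best constant in the $L^p$-inequality for weakly differentially subordinated purely discontinuous martingales, and that it bounds the norms of a large class of even Fourier multipliers. For the Hilbert transform one has the bound $\beta_{p,X}^2$ \cite{Gar}, and Lorist and van Neerven \cite{LvN} recently proved that the square is needed.

Much less is known about what the UMD property says about the subspaces of $X$. (Subspaces are closed and infinite dimensional throughout.) The familiar UMD spaces are saturated with classical sequence spaces. For instance, every subspace of $L^q$, $1<q<\infty$, contains some $\ell^r$ \cite{Ald,KM}, and the same is true in reflexive Orlicz sequence spaces \cite{LT}. The larger class of superreflexive spaces behaves differently: following Tsirelson \cite{Tsi}, Figiel and Johnson \cite{FJ} built a uniformly convex space with no subsymmetric basic sequence, and hence with no $\ell^r$. Constructions of this kind iterate two different ways of summing, and Qiu \cite{Qiu} showed that iterating $\ell^p(\ell^q)$, $p\neq q$, makes the UMD constant grow exponentially. Recent results confirm that martingale inequalities do exclude pathologies. Huang and Zhu \cite{HZ} proved that every normalized weakly null sequence in a UMD space has an unconditional subsequence, which rules out the examples of Gowers and Maurey \cite{GM}. Gao and Huang \cite{GH} used martingale transforms to find copies of $\ell^r$ in subspaces of noncommutative $L^q$-spaces.

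This leads to Tsirelson's problem for UMD spaces: must an infinite dimensional UMD space contain some $\ell^r$? Our main result is a negative answer, even for spaces whose UMD constants are almost those of a Hilbert space. Recall that these equal $p^*-1$, where $p^*=\max\{p,p/(p-1)\}$.

\begin{theorem}\label{thm:introexample}
For every $\eps\in(0,\frac12]$ there is a Banach space $X$ with a subsymmetric basis such that
\[
\beta_{p,X}\leq(1+\eps)(p^*-1)\quad\text{whenever }p^*\leq 1/\eps,
\]
and $X$ contains no symmetric basic sequence. In particular, $X$ contains no isomorphic copy of any $\ell^r$.
\end{theorem}

In this range of $p$, the martingale and multiplier inequalities of \cite{Y} therefore hold in $X$ with the Hilbert space constant, up to the factor $1+\eps$. The Hilbert transform has norm at most $(1+\eps)^2$ on $L^2(\mathbb R;X)$. Yet no subspace of $X$ embeds into an $L^q$-space with $q<\infty$.

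Our second result shows that ``symmetric'' cannot be replaced by ``subsymmetric'' in the conclusion of Theorem \ref{thm:introexample}. A Banach space is called \emph{minimal} if it embeds into each of its subspaces.

\begin{theorem}\label{thm:introsubsym}
Every normalized weakly null sequence in a UMD space has a subsymmetric subsequence. Consequently, every infinite dimensional UMD space has a minimal subspace with a subsymmetric basis.
\end{theorem}

This strengthens the theorem of Huang and Zhu. It also locates UMD spaces in the classification of Banach spaces by their subspaces due to Gowers and to Ferenczi and Rosendal (see \cite{FR}): they are saturated with minimal spaces.

Theorem \ref{thm:introsubsym} is proved in Section \ref{sec:subsym}. We compare a martingale running along a random branch of a tree with the tangent martingale obtained by replacing each node by its next sibling. Theorem \ref{thm:introexample} is proved in Section \ref{sec:example}. Up to a factor close to $1$, the norm of $X$ is
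\[
x\mapsto\|\Lambda_1\Lambda_2\Lambda_3\cdots x\|,
\]
where the $\Lambda_j$ are homogeneous nonlinear maps between Hilbert spaces which almost commute with martingale transforms. The map $\Lambda_j$ enlarges those parts of a vector which are concentrated in a few of its quantile intervals. The main point is that this concentration can be predicted while the vector is being revealed, whatever the order of revealing. Section \ref{sec:further} contains two further consequences of the construction.

Several of the ideas have antecedents. Commutator estimates for nonlinear multipliers were connected with the UMD property by Kalton \cite{Kal}. The test vectors in Subsection \ref{subsec:blocks} are modelled on the rapidly increasing sequences of Schlumprecht \cite{Sch}, and nonlinear maps between spheres are central to the solution of the distortion problem by Odell and Schlumprecht \cite{OS}. Without the UMD requirement, spaces with a subsymmetric basis and no symmetric basic sequence are known among the Tirilman spaces (see \cite{CS}).

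\section{Preliminaries}

The scalar field is either $\mathbb R$ or $\mathbb C$, and $\mathbb N=\{1,2,\ldots\}$. For a Banach space-valued random variable $\xi$ we write $\|\xi\|_{L^p}=(\mathbb E\|\xi\|^p)^{1/p}$.

\subsection{UMD Banach spaces}
Let $1<p<\infty$. The constant $\beta_{p,X}$ is the least $\beta$ such that $\|\sum_k\alpha_kd_k\|_{L^p}\leq\beta\|\sum_kd_k\|_{L^p}$ for all finite $X$-valued martingale difference sequences $(d_k)$ and all unimodular scalars $\alpha_k$. The space $X$ is \emph{UMD} if this constant is finite. UMD spaces are reflexive and have nontrivial type; see \cite{HNVW}.

We will use the following special case of the inequality for tangent sequences of Hitczenko and McConnell (see \cite{McC} and \cite[Section 4.4]{HNVW}).

\begin{lemma}\label{lem:tangent}
Let $\xi_1,\ldots,\xi_N$ be independent, each uniformly distributed on a finite set, and let $\pi_k$ be a permutation of the $k$-th set. Let $h_k$ be $X$-valued functions with mean zero in the last variable, and put
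\[
d_k=h_k(\xi_1,\ldots,\xi_k),\qquad d_k'=h_k(\xi_1,\ldots,\xi_{k-1},\pi_k\xi_k).
\]
Then each of the norms $\|\sum d_k\|_{L^p}$, $\|\sum d_k'\|_{L^p}$ is at most $\beta_{p,X}^2$ times the other.
\end{lemma}

\begin{proof}
Let $(\tilde\xi_k)$ be an independent copy of $(\xi_k)$, and let $\tilde d_k=h_k(\xi_1,\ldots,\xi_{k-1},\tilde\xi_k)$. At step $k$ reveal first the unordered pair $\{\xi_k,\tilde\xi_k\}$ and then its order. This makes $\frac12(d_1+\tilde d_1),\frac12(d_1-\tilde d_1),\frac12(d_2+\tilde d_2),\ldots$ a martingale difference sequence with sum $\sum d_k$ and alternating sum $\sum\tilde d_k$. So the norms of these two sums agree up to the factor $\beta_{p,X}$. The same applies to $(d_k')$, whose decoupled sum has the same distribution as $\sum\tilde d_k$.
\end{proof}

\subsection{Martingales}
A \emph{Paley--Walsh martingale} $(f_k)_{k=0}^N$ is a martingale for the coordinate filtration of $\{-1,1\}^N$, with $f_0$ constant. We put $f_{-1}=0$ and $df_k=f_k-f_{k-1}$. Its \emph{transform} by scalars $\alpha_0,\ldots,\alpha_N$ with $|\alpha_k|\leq1$ is the martingale $g$ with $dg_k=\alpha_kdf_k$. Paley--Walsh martingales suffice to compute $\beta_{p,X}$ \cite[Theorem 4.2.5]{HNVW}.

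If $f$ takes values in a Hilbert space, then Burkholder's inequality \cite{Burk88} gives
\begin{equation}\label{eq:burk}
\|g_N\|_{L^p}\leq(p^*-1)\|f_N\|_{L^p}.
\end{equation}
If this Hilbert space is $L^2(S)$, then the lattice version of Doob's inequality gives
\begin{equation}\label{eq:doob}
\bigl\|\max_{k\leq N}|f_k|\bigr\|_{L^p}\leq K_p\|f_N\|_{L^p},
\end{equation}
where the maximum is taken pointwise on $S$, and $K_p$ is locally bounded on $(1,\infty)$. This is \cite[Theorem 3.2.7]{HNVW} for $\ell^2$, and it extends to $L^2(S)$ by approximation with simple functions.

\subsection{Basic sequences}
We follow \cite{LT}. A basic sequence is \emph{subsymmetric} if it is unconditional and equivalent to all its subsequences. It is \emph{symmetric} if it is equivalent to all its permutations, and then the equivalence constants are uniformly bounded. A norm on the space $c_{00}$ of finitely supported sequences is \emph{spreading} if it is unchanged when zeros are inserted. It is \emph{suppression unconditional} if it does not increase when entries are replaced by zeros.

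The theorem of Brunel and Sucheston \cite{BS} (see also \cite{BL}) states the following. Given $\delta>0$, every normalized weakly null sequence has a subsequence $(x_n)$ for which
\[
\|a\|_{\rm sp}:=\lim_{n_1\to\infty}\Bigl\|\sum_{k=1}^ma_kx_{n_k}\Bigr\|\qquad(n_1<\cdots<n_m)
\]
exists and defines a spreading, suppression unconditional norm, the \emph{spreading model}. Moreover, the norm of the sum is within $\delta$ of its limit if $n_1\geq m$ and all $|a_k|\leq1$.

\subsection{Entropy}
We write $\Ent(Y)$ and $\Ent(Y|Z)$ for the Shannon entropy and the conditional entropy of countably valued random variables, using natural logarithms. If $Y$ takes values in $\{0,1,2,\ldots\}$, comparison with the distribution $(2^{-y-1})_{y\geq0}$ gives
\begin{equation}\label{eq:geom}
\Ent(Y)\leq(1+\mathbb EY)\log2.
\end{equation}

\section{UMD Banach spaces and subsymmetric sequences}\label{sec:subsym}

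In this section we prove the following quantitative form of Theorem \ref{thm:introsubsym}.

\begin{theorem}\label{thm:subsym}
Let $X$ be a UMD space, $1<p<\infty$ and $C>\beta_{p,X}^2$. Every normalized weakly null sequence in $X$ has a subsequence $(y_k)$ such that, for some spreading and suppression unconditional norm $\tn{\cdot}$,
\[
C^{-1}\tn a\leq\Bigl\|\sum_ka_ky_k\Bigr\|\leq C\tn a,\qquad a\in c_{00}.
\]
\end{theorem}

We begin with some notation. Write $\beta=\beta_{p,X}$, fix $\delta\in(0,1)$, and pass to a subsequence $(x_n)$ as in the theorem of Brunel and Sucheston. Our norm is the spreading model read backwards:
\[
\tn{(a_1,\ldots,a_m)}:=\|(a_m,\ldots,a_1)\|_{\rm sp}.
\]
This is a well defined, spreading and suppression unconditional norm on $c_{00}$. It satisfies $\max|a_k|\leq\tn a\leq\sum|a_k|$ and
\begin{equation}\label{eq:reverse}
\biggl|\,\Bigl\|\sum_{k=1}^ma_kx_{n_k}\Bigr\|-\tn a\,\biggr|\leq\delta
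\quad\text{if } n_1>\cdots>n_m\geq m\text{ and all }|a_k|\leq1.
\end{equation}
The norm $\tn\cdot$ inherits nontrivial type from $X$. Since it is unconditional, the vector $\mathbf 1_L$ consisting of $L$ ones satisfies $\tn{\mathbf 1_L}=o(L)$. We can therefore choose integers $L_k$ such that
\begin{equation}\label{eq:Lk}
\frac{\tn{\mathbf 1_{L_k}}+\delta}{L_k}\leq\delta2^{-k},\qquad 2L_k^{-1/p}\leq\delta2^{-k},\qquad k\geq1.
\end{equation}
Let $D_k$ be a finite $\delta2^{-k}$-net in the unit ball of the scalar field.

A \emph{word} of length $m\geq0$ is a sequence $w=((a_1,n_1),\ldots,(a_m,n_m))$ with $a_k\in D_k$ and $1\leq n_1<\cdots<n_m$. We put
\[
a(w)=(a_1,\ldots,a_m),\qquad x(w)=\sum_{k=1}^ma_kx_{n_k},
\]
and write $w^\frown(a,n)$ for the word extended by one pair. Given a set $\mathcal W$ of words, let $\overline{\mathcal W}$ be the smallest set containing $\mathcal W$ with the following property: if for some $a$ one has $w^\frown(a,n)\in\overline{\mathcal W}$ for infinitely many $n$, then $w\in\overline{\mathcal W}$. This set is obtained by transfinite iteration, so its members have ordinal ranks. For each $w\in\overline{\mathcal W}\setminus\mathcal W$ there is a scalar $a_w$ such that, for infinitely many $n$, the word $w^\frown(a_w,n)$ belongs to $\overline{\mathcal W}$ and has smaller rank than $w$.

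\begin{lemma}\label{lem:randomword}
If $\overline{\mathcal W}$ contains the empty word, then there is a random word $w$ taking finitely many values, all in $\mathcal W$, such that
\[
\|x(w)\|_{L^p}\leq\beta^2\bigl(\bigl\|\tn{a(w)}\bigr\|_{L^p}+4\delta\bigr),\qquad
\bigl\|\tn{a(w)}\bigr\|_{L^p}\leq\beta^2\bigl(\|x(w)\|_{L^p}+4\delta\bigr).
\]
\end{lemma}

\begin{proof}
We claim that every word in $\overline{\mathcal W}$ is the root of a finite tree of words with the following properties. The leaves belong to $\mathcal W$. To every other node $v$, of length $k-1$ say, there are attached integers
\[
L_k\leq n(v,1)<\cdots<n(v,L_k+1),
\]
and the children of $v$ are $v^\frown(a_v,n(v,i))$, $1\leq i\leq L_k$. Finally,
\begin{equation}\label{eq:depthfirst}
n(v,i+1)\text{ exceeds all integers attached to the $i$-th child of }v.
\end{equation}
This follows by induction on the rank. For $v\in\mathcal W$ take a single node. Otherwise choose $n(v,1)\geq L_k$ so that the first child has smaller rank, and build the tree of that child. Then choose $n(v,2)$ in the same way, larger than all integers used so far, and continue. The last integer $n(v,L_k+1)$ only has to be large.

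Take such a tree rooted at the empty word, and let $N$ be its height. Let $\xi_1,\ldots,\xi_N$ be independent, with $\xi_k$ uniform on $\{1,\ldots,L_k\}$. Starting at the root $v_0$, let $v_k$ be the $\xi_k$-th child of $v_{k-1}$, until a leaf $w=v_m$ is reached. For $1\leq i\leq L_k+1$ put
\[
z_k(i)=a_{v_{k-1}}x_{n(v_{k-1},i)}\ \text{ if }k\leq m,\qquad z_k(i)=0\ \text{ if }m<k\leq N.
\]
These vectors are determined by $\xi_1,\ldots,\xi_{k-1}$. By \eqref{eq:reverse} and \eqref{eq:Lk}, the mean $\bar z_k$ of $z_k(1),\ldots,z_k(L_k)$ has norm at most $\delta2^{-k}$. Let $\pi_k$ be the cyclic shift $i\mapsto i+1$ of $\{1,\ldots,L_k\}$, and set
\[
d_k=z_k(\xi_k)-\bar z_k,\qquad d_k'=z_k(\pi_k\xi_k)-\bar z_k,\qquad y=\sum_kz_k(\xi_k+1).
\]
We have $\pi_k\xi_k=\xi_k+1$ outside an event of probability $1/L_k$. Hence \eqref{eq:Lk} gives
\[
\Bigl\|\sum_kd_k-x(w)\Bigr\|_{L^p}\leq\delta,\qquad
\Bigl\|\sum_kd_k'-y\Bigr\|_{L^p}\leq2\delta.
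\]
The vector $y$ has the coefficients $a(w)$, placed at the indices $n_k^+=n(v_{k-1},\xi_k+1)$. By \eqref{eq:depthfirst} these indices decrease. Also $n_m^+$ exceeds the last index of the word $w$, which is at least $m$. Thus \eqref{eq:reverse} gives $\bigl|\|y\|-\tn{a(w)}\bigr|\leq\delta$ at every point of the probability space. It remains to apply Lemma \ref{lem:tangent} to $(d_k)$ and $(d_k')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subsym}]
Let
\begin{align*}
\mathcal W_1&=\{w:\ \tn{a(w)}\leq1+\delta,\ \|x(w)\|>\beta^2(1+5\delta)\},\\
\mathcal W_2&=\{w:\ \tn{a(w)}\geq1-\delta,\ \|x(w)\|<\beta^{-2}(1-\delta)-4\delta\}.
\end{align*}
Call a word good if it belongs to neither $\overline{\mathcal W_1}$ nor $\overline{\mathcal W_2}$. The empty word is good by Lemma \ref{lem:randomword}. If $w$ is good, then for each $a$ the word $w^\frown(a,n)$ is good for all large $n$. As the nets $D_k$ are finite, we can choose $n_1<n_2<\cdots$ inductively so that $((a_k,n_k))_{k\leq m}$ is good for all $m$ and all $a_k\in D_k$.

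Let $b\in c_{00}$ with $\tn b=1$. Then $|b_k|\leq1$, so there are $a_k\in D_k$, $k\leq m=\max\supp b$, with $\sum_{k\leq m}|a_k-b_k|\leq\delta$. The corresponding word lies in neither $\mathcal W_1$ nor $\mathcal W_2$, and therefore
\[
\beta^{-2}(1-\delta)-5\delta\leq\Bigl\|\sum_kb_kx_{n_k}\Bigr\|\leq\beta^2(1+5\delta)+\delta.
\]
For small $\delta$ this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introsubsym}]
The first statement follows from Theorem \ref{thm:subsym}. By reflexivity, every subspace of a UMD space contains a normalized weakly null sequence, and hence a subsymmetric basic sequence. Pelczar \cite{Pel} proved that any Banach space with this property has a minimal subspace. Subspaces of a minimal space are minimal, so we may pass to one with a subsymmetric basis.
\end{proof}

\begin{remark}
The proof shows that a UMD space contains $\ell^r$ as soon as some normalized weakly null sequence in it has a spreading model equivalent to the $\ell^r$-norm. So the space of Theorem \ref{thm:introexample} has no such spreading model either.
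\end{remark}

\section{A UMD space without symmetric sequences}\label{sec:example}

Theorem \ref{thm:introexample} will follow from the next result by taking $M_j=j$.

\begin{theorem}\label{thm:example}
Let $\eps\in(0,\frac12]$, and let $M_j\geq1$ for $j\in\mathbb N$. There is a spreading, $1$-unconditional norm on $c_{00}$ whose completion $X$ has the following properties.
\begin{enumerate}
\item[(i)] $\beta_{p,X}\leq(1+\eps)(p^*-1)$ whenever $p^*\leq1/\eps$.
\item[(ii)] $\|x\|_{\ell^2}\leq\|x\|_X\leq\bigl(\prod_jM_j\bigr)\|x\|_{\ell^2}$, where the product may be infinite.
\item[(iii)] For every seminormalized block sequence $(x_i)$ in $X$ and every $k\in\mathbb N$ there are nonzero $a,b\in c_{00}$, which are permutations of each other, such that
\[
\Bigl\|\sum_ia_ix_i\Bigr\|_X\geq\frac{M_k}{1+\eps}\Bigl\|\sum_ib_ix_i\Bigr\|_X.
\]
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

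\subsection{Predicting concentration}
Let $S$ be the set of pairs $s=(t,\sigma)$, where $t>0$ and $\sigma$ is a finite subset of $\mathbb N$. We equip $S$ with the product of Lebesgue measure and counting measure. In this section $\|\cdot\|$ without a subscript is the norm of $L^2(S)$, and $\|\cdot\|_1$ is the norm of $L^1(S)$. We call $t$ the \emph{position} of $s$, and define its \emph{colour} by
\[
c(t,\sigma)=\min\sigma\ \text{ if }\sigma\neq\varnothing,\qquad c(t,\varnothing)=-\lceil t\rceil.
\]
An interval of positions is identified with the set of points of $S$ having these positions. For $0\leq u\in L^1(S)$ we write $u(A)=\int_Au$.

\begin{defi}
Fix an integer $n\geq2$, and let $0\leq u\in L^1(S)$. Divide $(0,\infty)$ into $n$ intervals $I$ with $u(I)=\|u\|_1/n$, the \emph{quantile intervals} of $u$. If $u(s)>0$, and $s$ lies in the colour class $C$ and the quantile interval $I$, put
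\[
\lambda_u(s)=\frac{u(C\cap I)}{u(C)},\qquad\theta_u(s)=\Theta(\lambda_u(s)),\quad\text{where}\quad\Theta(\lambda)=\max\Bigl\{0,1+\frac{2\log\lambda}{\log n}\Bigr\}.
\]
Put $\theta_u(s)=0$ if $u(s)=0$.
\end{defi}

The function $\theta_u:S\to[0,1]$ is defined almost everywhere. It does not depend on the choice of the intervals, and it is unchanged if $u$ is multiplied by a positive constant. It equals $1$ on a colour confined to one quantile interval, and it vanishes where $\lambda_u\leq n^{-1/2}$. Set
\[
\eta=26/\log n.
\]

\begin{prop}\label{prop:predict}
To all sequences $0=u_{-1}\leq u_0\leq\cdots\leq u_N$ in $L^1(S)$ one can assign measurable functions $\vartheta_0,\ldots,\vartheta_N:S\to[0,1]$ in such a way that $\vartheta_k$ depends only on $u_0,\ldots,u_k$ (and not on $N$), and
\[
\sum_{k=0}^N\int_S(u_k-u_{k-1})\,|\vartheta_k-\theta_{u_N}|\leq\eta\|u_N\|_1.
\]
\end{prop}

The difficulty is that the final quantile intervals are not known in advance. We replace them by cells which are split when they become full, like the nodes of a B-tree \cite{BM}.

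\begin{proof}
Put $T_k=\|u_k\|_1$, and assume that $T=T_N>0$. Let $\mu$ be the measure on $(0,T]\times S$ with density
\[
\frac{u_k(s)-u_{k-1}(s)}{T_k-T_{k-1}}\quad\text{at }(\tau,s),\qquad\tau\in(T_{k-1},T_k].
\]
We regard $\tau$ as time. The marginals of $\mu$ are Lebesgue measure and $u_N$. Random variables will be defined on $(0,T]\times S$ with the probability $\mu/T$. Two of them are the colour $c$ and the quantile interval $J$ of $u_N$ containing $s$.

\emph{Step 1: labels.} For $r\in\mathbb Z$ with $2^r<T$, the $r$-th \emph{epoch} is the time interval $(2^r,2^{r+1}]\cap(0,T]$. During this epoch we maintain a partition of $(0,\infty)$ into intervals, called cells, starting afresh with a single cell. The \emph{content} of a cell $I$ at time $\tau$ is $\mu((2^r,\tau]\times I)$. Let $h=2^r/n$. Whenever the content of a cell reaches $2h$, we split the cell, at the leftmost possible point, into two cells of content $h$.

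The \emph{label} $Z(\tau,s)$ is the pair formed by the epoch of $\tau$ and the cell containing $s$ at time $\tau$. It is determined by $s$, $\tau$ and the restriction of $\mu$ to $(0,\tau]\times S$.

\emph{Step 2: the labels nearly determine the quantile intervals, and conversely.} We show that
\begin{equation}\label{eq:entropy}
\Ent(Z|J)+\Ent(J|Z)\leq11.
\end{equation}
For a point $(\tau,s)$ let $R$ be the number of epochs after that of $\tau$. Let $B$ be the cell containing $s$ at the end of the epoch of $\tau$. Let $D$ be the number of splits which lead from the cell in $Z(\tau,s)$ to $B$. Then $Z$ is a function of $(R,B,D)$, because its cell is the $D$-th ancestor of $B$ in the tree of splits.

The event $\{R=i\}$ has probability at most $2^{-i}$, so $\mathbb ER\leq2$. Consider the $r$-th epoch, and let $e\leq nh$ be its length. After the first split, all cells have content at least $h$. Hence there are at most $e/h$ splits, and at most $n$ cells at the end. A split contributes to $D$ only at the points which make up the content of the cell being split, and these have mass $2h$. So the integral of $D$ over the epoch is at most $2e$. Summing over the epochs gives $\mathbb ED\leq2$.

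For fixed $R$, the pair $(B,J)$ takes at most $2n$ values, since it comes from two partitions of a half-line into at most $n$ intervals each. By \eqref{eq:geom},
\[
\Ent(Z,J)\leq\Ent(R)+\Ent(D)+\log(2n)\leq\log n+7\log2.
\]
On the other hand, $\Ent(J)=\log n$. Each label of the $r$-th epoch has mass at most $2^{r+1}/n\leq2T/n$, so $\Ent(Z)\geq\log n-\log2$. The left-hand side of \eqref{eq:entropy} equals $2\Ent(Z,J)-\Ent(Z)-\Ent(J)$, and is therefore at most $15\log2<11$.

\emph{Step 3: the prediction.} For a countably valued random variable $Y$, let $P_Y(\tau,s)$ be the probability of the level set of $Y$ containing $(\tau,s)$. Let $P_Y^-(\tau,s)$ be the probability of the part of this level set lying in $(0,\tau]\times S$. Time has a continuous distribution on each level set, so $P^-_Y/P_Y$ is uniform on $(0,1)$, and $\mathbb E\log(P_Y/P_Y^-)=1$. We have
\[
\lambda_{u_N}=\frac{P_{(c,J)}}{P_c},\qquad\text{and we define}\qquad\widehat\lambda=\frac{P^-_{(c,Z)}}{P^-_c},
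\]
with $\widehat\lambda=1$ where the numerator vanishes. The normalization $1/T$ cancels, so $\widehat\lambda(\tau,\cdot)$ is determined by the restriction of $\mu$ to $(0,\tau]\times S$. Almost surely,
\[
\Bigl|\log\frac{\widehat\lambda}{\lambda_{u_N}}\Bigr|\leq
\log\frac{P_c}{P_c^-}+\log\frac{P_{(c,Z)}}{P^-_{(c,Z)}}
+\log\frac{P_{(c,Z)}}{P_{(c,Z,J)}}+\log\frac{P_{(c,J)}}{P_{(c,Z,J)}}.
\]
The right-hand side has expectation $2+\Ent(J|c,Z)+\Ent(Z|c,J)$. Conditioning reduces entropy, so this is at most $13$ by \eqref{eq:entropy}. Hence
\[
\int|\Theta(\widehat\lambda)-\theta_{u_N}|\,d\mu\leq\frac{2}{\log n}\cdot13\,T=\eta T.
\]
Let $\vartheta_k(s)$ be the average of $\Theta(\widehat\lambda(\tau,s))$ over $\tau\in(T_{k-1},T_k]$, and let $\vartheta_k=0$ if this interval is empty. The assertion follows from the triangle inequality.
\end{proof}

Let $0\leq v\leq u$. The sequences $(v)$ and $(v,u)$ receive the same function $\vartheta_0$. Applying Proposition \ref{prop:predict} to both gives
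\begin{equation}\label{eq:robust}
\int_Sv\,|\theta_v-\theta_u|\leq2\eta\|u\|_1.
\end{equation}

The next lemma turns the prediction into a linearization along paths. It is purely deterministic.

\begin{lemma}\label{lem:path}
Assume that $\eta\leq1$, and let $\varphi(y)$ be either $\sqrt y$ or $\sqrt{1-y}$. To all sequences $0\leq a_0\leq\cdots\leq a_N$ in $L^2(S)$ one can assign measurable functions $\psi_k:S\to[0,1]$, with $\psi_k$ depending only on $a_0,\ldots,a_k$, such that
\[
\Bigl\|\varphi(\theta_{|g_N|^2})g_N-\sum_{k=0}^N\psi_k(g_k-g_{k-1})\Bigr\|\leq8\eta^{1/4}\|a_N\|
\]
whenever $g_{-1}=0$ and $g_k\in L^2(S)$ satisfy $|g_k|\leq a_k$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:predict} to $u_k=a_k^2$. Put $a_{-1}=0$, $\Delta_k=a_k-a_{k-1}$ and
\[
\psi_k=\frac1{a_k}\sum_{l=0}^k\Delta_l\,\varphi(\vartheta_l),
\]
with $\psi_k=0$ where $a_k=0$. Write $\phi=\varphi(\theta_{u_N})$, $b_k=\varphi(\vartheta_k)-\phi$, $B_k=\psi_k-\phi$ and $B_{-1}=0$. We argue pointwise on $S$. Since $|\varphi(y)-\varphi(y')|^2\leq|y-y'|$, we have $b_k^2\leq|\vartheta_k-\theta_{u_N}|\leq1$.

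The identity $a_kB_k-a_{k-1}B_{k-1}=\Delta_kb_k$ has the two consequences
\begin{align*}
a_{k-1}(B_k-B_{k-1})&=\Delta_k(b_k-B_k),\\
\Delta_k(2b_kB_k-B_k^2)&\geq a_kB_k^2-a_{k-1}B_{k-1}^2.
\end{align*}
Summing the second one and applying the Cauchy--Schwarz inequality gives Hardy's inequality $\sum\Delta_kB_k^2\leq4\sum\Delta_kb_k^2$. Using the first one and summation by parts, we get
\begin{align*}
\Bigl|\sum_k\psi_k(g_k-g_{k-1})-\phi g_N\Bigr|
&=\Bigl|B_Ng_N-\sum_k(B_k-B_{k-1})g_{k-1}\Bigr|\\
&\leq\sum_k\Delta_k(2|b_k|+|B_k|)\leq4\Bigl(a_N\sum_k\Delta_kb_k^2\Bigr)^{1/2}.
\end{align*}
The indices with $a_k\leq\eta^{1/2}a_N$ contribute at most $\eta^{1/2}a_N^2$ to $a_N\sum\Delta_kb_k^2$. For the other indices, $a_N\Delta_k\leq\eta^{-1/2}(u_k-u_{k-1})$. Integrating over $S$ and using Proposition \ref{prop:predict}, we obtain
\[
\Bigl\|\sum_k\psi_k(g_k-g_{k-1})-\phi g_N\Bigr\|^2\leq32\eta^{1/2}\|a_N\|^2.
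\]
Finally, \eqref{eq:robust} gives $\|(\varphi(\theta_{|g_N|^2})-\phi)g_N\|^2\leq2\eta\|a_N\|^2$, and $\sqrt{32}+\sqrt2<8$.
\end{proof}

\subsection{The maps $\Lambda_j$}
Let $\eps$ and $(M_j)$ be as in Theorem \ref{thm:example}. Let $K\geq1$ bound the constants $K_p$ of \eqref{eq:doob} for $p^*\leq1/\eps$. Choose $\eps_1\in(0,\eps)$ such that
\[
\rho:=\frac{1+\eps_1}{1-\eps_1/\eps}\quad\text{satisfies}\quad\rho^2\leq1+\eps.
\]
Put $n_0=1$. Given $\eps_j$ and $n_{j-1}$, choose a multiple $n_j\geq2$ of $n_{j-1}$ so large that the first of the following relations holds, and define $\eps_{j+1}$ by the second:
\begin{equation}\label{eq:parameters}
\delta_j:=16M_j\Bigl(\frac{26}{\log n_j}\Bigr)^{1/4}\leq\frac{\eps_j}{30(K+n_{j-1}^2)},\qquad
\eps_{j+1}:=\frac{\eps_j}{12n_jM_j}.
\end{equation}
Then $26/\log n_j\leq1$ and $n_j\to\infty$.

Let $H_j$ consist of the functions in $L^2(S)$ which vanish unless $\sigma\subset[j,\infty)$. Thus $H_1\supset H_2\supset\cdots$. Let $V_j:H_{j+1}\to H_j$ be the linear isometry which moves the value at $(t,\sigma)$ to $(t,\sigma\cup\{j\})$. It keeps positions and changes all colours to $j$. Its range is orthogonal to $H_{j+1}$. Define
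\[
\Lambda_j:H_{j+1}\to H_j,\qquad\Lambda_jx=\sqrt{1-\theta}\,x+M_jV_j\bigl(\sqrt\theta\,x\bigr),
\]
where $\theta=\theta_{|x|^2}$ is computed with $n=n_j$. This map commutes with multiplication by scalars, and
\begin{equation}\label{eq:size}
\|x\|\leq\|\Lambda_jx\|\leq M_j\|x\|.
\end{equation}

\begin{lemma}\label{lem:Lambda}
To all sequences $0\leq a_0\leq\cdots\leq a_N$ in $H_{j+1}$ one can assign linear operators $A_k:H_{j+1}\to H_j$ of norm at most $2M_j$, with $A_k$ depending only on $a_0,\ldots,a_k$, such that
\begin{equation}\label{eq:linearize}
\Bigl\|\Lambda_jg_N-\sum_{k=0}^NA_k(g_k-g_{k-1})\Bigr\|\leq\delta_j\|a_N\|
\end{equation}
whenever $g_{-1}=0$ and $|g_k|\leq a_k$. Moreover, for vectors in $H_{j+1}$,
\begin{align}
\Bigl\|\Lambda_j\sum_{l=1}^mx_l-\sum_{l=1}^m\Lambda_jx_l\Bigr\|&\leq(m+1)\delta_j\sum_{l=1}^m\|x_l\|,\label{eq:additive}\\
\|\Lambda_jx-\Lambda_jy\|&\leq2M_j\|x-y\|+2\delta_j(\|x\|+\|y\|).\label{eq:lipschitz}
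\end{align}
\end{lemma}

\begin{proof}
Let $\psi_k$ and $\psi_k'$ be given by Lemma \ref{lem:path} for $\sqrt{1-y}$ and $\sqrt y$ respectively, and put $A_kx=\psi_kx+M_jV_j(\psi_k'x)$. This gives \eqref{eq:linearize}. The other two estimates follow from the case $N=0$, with $a_0=\sum|x_l|$ and $a_0=|x|+|y|$ respectively.
\end{proof}

By \eqref{eq:parameters}, \eqref{eq:size} and \eqref{eq:lipschitz}, for $x,y\in H_{j+1}$ we have
\begin{equation}\label{eq:propagate}
\|x-y\|\leq3n_j\eps_{j+1}\|y\|\quad\Longrightarrow\quad\|\Lambda_jx-\Lambda_jy\|\leq\eps_j\|\Lambda_jy\|.
\end{equation}

We embed $c_{00}$ into all the spaces $H_j$ by identifying the $i$-th unit vector with the indicator of $(i-1,i]\times\{\varnothing\}$, which is the colour class $-i$. Let $x\in c_{00}$ and $x(i)\neq0$. On this colour class, $\lambda_{|x|^2}\leq\|x\|^2/(n_j|x(i)|^2)$, which is at most $n_j^{-1/2}$ for large $j$. So $\Lambda_jx=x$ for all large $j$, and we can define
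\[
Q_j:c_{00}\to H_j,\qquad Q_jx=\Lambda_j\Lambda_{j+1}\cdots\Lambda_{j'}x\quad\text{for all sufficiently large }j'.
\]
We have $Q_j=\Lambda_jQ_{j+1}$. On any finite set of vectors $Q_j$ is the identity for large $j$, which allows us to argue by downward induction on $j$. The function $Q_jx$ has finitely many colours. It \emph{lies over} $x$, by which we mean that its positions belong to the intervals $(i-1,i]$ with $i\in\supp x$.

\begin{lemma}\label{lem:Qadditive}
If $m\leq n_{j-1}^2$ and $x_1,\ldots,x_m\in c_{00}$, then
\[
\Bigl\|Q_j\sum_lx_l-\sum_lQ_jx_l\Bigr\|\leq\eps_j\sum_l\|Q_jx_l\|.
\]
\end{lemma}

\begin{proof}
Assume the estimate for $j+1$, and put $\Sigma=\sum\|Q_{j+1}x_l\|$. By \eqref{eq:lipschitz} and \eqref{eq:additive}, the left-hand side is at most
\[
\bigl(2M_j\eps_{j+1}+6\delta_j+(m+1)\delta_j\bigr)\Sigma\leq\eps_j\Sigma.
\]
By \eqref{eq:size}, $\Sigma\leq\sum\|Q_jx_l\|$.
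\end{proof}

\subsection{The norm and its UMD constant}

\begin{lemma}\label{lem:transfer}
Let $p^*\leq1/\eps$. Let $(f_k)_{k=0}^N$ be a $c_{00}$-valued Paley--Walsh martingale, and let $g$ be its transform by $(\alpha_k)$. For every $j$ there is an $H_j$-valued Paley--Walsh martingale $F$ whose transform $G$ by $(\alpha_k)$ satisfies
\[
\|Q_jf_N-F_N\|_{L^p}+\|Q_jg_N-G_N\|_{L^p}\leq\eps_j\bigl(\|Q_jf_N\|_{L^p}+\|Q_jg_N\|_{L^p}\bigr).
\]
\end{lemma}

\begin{proof}
For large $j$ take $F=f$. Suppose that $F$ and $G$ have been found for $j+1$, and put $\Sigma=\|Q_{j+1}f_N\|_{L^p}+\|Q_{j+1}g_N\|_{L^p}$. Then $\|F_N\|_{L^p}+\|G_N\|_{L^p}\leq2\Sigma$. Define, pointwise on $S$,
\[
a_k=\max_{0\leq l\leq k}\bigl(|F_{l-1}|+|G_{l-1}|+|dF_l|\bigr).
\]
This process is increasing and dominates $|F_k|$ and $|G_k|$. It is predictable, because $|dF_l|$ does not depend on the $l$-th coordinate of $\{-1,1\}^N$. Since $a_N\leq3\max_k|F_k|+\max_k|G_k|$, we have $\|a_N\|_{L^p}\leq6K\Sigma$ by \eqref{eq:doob}.

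Apply Lemma \ref{lem:Lambda} at each point of $\{-1,1\}^N$. The operators $A_k$ are predictable, and $A_0$ is constant. So $dF'_k=A_kdF_k$ defines an $H_j$-valued Paley--Walsh martingale, and its transform by $(\alpha_k)$ is given by $dG_k'=A_kdG_k$. By \eqref{eq:linearize} and \eqref{eq:lipschitz},
\begin{align*}
\|\Lambda_jF_N-F_N'\|_{L^p}+\|\Lambda_jG_N-G_N'\|_{L^p}&\leq12K\delta_j\Sigma,\\
\|Q_jf_N-\Lambda_jF_N\|_{L^p}+\|Q_jg_N-\Lambda_jG_N\|_{L^p}&\leq(2M_j\eps_{j+1}+6\delta_j)\Sigma.
\end{align*}
The sum of the right-hand sides is at most $\eps_j\Sigma$. In view of \eqref{eq:size}, the martingale $F'$ has the required property for $j$.
\end{proof}

Put $q(x)=\|Q_1x\|$ for $x\in c_{00}$. Lemma \ref{lem:transfer} with $j=1$ and \eqref{eq:burk} give
\[
\|q(g_N)\|_{L^p}\leq(p^*-1)\bigl((1+\eps_1)\|q(f_N)\|_{L^p}+\eps_1\|q(g_N)\|_{L^p}\bigr).
\]
Absorbing the last term, we arrive at
\begin{equation}\label{eq:qUMD}
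\|q(g_N)\|_{L^p}\leq\rho\,(p^*-1)\|q(f_N)\|_{L^p},\qquad p^*\leq1/\eps.
\end{equation}

The function $q$ is absolutely homogeneous, and \eqref{eq:qUMD} forces it to be almost convex. Indeed, let $x=\sum_{l=1}^mx_l$ with $x_l\neq0$, and let $p_l>0$ be dyadic rationals with sum $1$. Take $f_N$ equal to $x_l/p_l$ with probability $p_l$, and take $\alpha_0=1$ and $\alpha_k=0$ for $k\geq1$. Then $g_N=x$, and \eqref{eq:qUMD} with $p=2$ gives $q(x)^2\leq\rho^2\sum_lq(x_l)^2/p_l$. Letting $p_l$ tend to $q(x_l)/\sum_iq(x_i)$, we get
\begin{equation}\label{eq:convex}
q\Bigl(\sum_lx_l\Bigr)\leq\rho\sum_lq(x_l).
\end{equation}

By construction, $q(x)$ depends only on the moduli of the nonzero entries of $x$, listed in their order. So $q$ extends to the finitely supported families indexed by $\mathbb Q$, and \eqref{eq:convex} remains true for them. For such a family put
\[
\|x\|_X=\inf\Bigl\{\sum_lq(x_l):\ x=\sum_lx_l\Bigr\},
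\]
the infimum being over finite sums of finitely supported families on $\mathbb Q$. This norm is invariant under unimodular multipliers and under increasing bijections of $\mathbb Q$. Its restriction to the families supported in $\mathbb N$ is therefore $1$-unconditional and spreading. We let $X$ be the completion of this restriction. By \eqref{eq:convex},
\begin{equation}\label{eq:equiv}
\|x\|_X\leq q(x)\leq\rho\|x\|_X,\qquad x\in c_{00}.
\end{equation}

\subsection{Block sequences}\label{subsec:blocks}
The \emph{colour distribution} of $y\in L^2(S)$ is the measure which gives the mass $\int_{\{c=\gamma\}}|y|^2$ to the colour $\gamma$. Call $y$ \emph{$n$-balanced} if $(0,\infty)$ can be divided into $n$ intervals such that the restrictions of $y$ to them all have the same colour distribution. Such intervals are quantile intervals of $|y|^2$. An $n_j$-balanced vector is $n_i$-balanced for all $i\leq j$, because $n_i$ divides $n_j$. If $y\in H_{j+1}$ is $n_j$-balanced, then $\lambda_{|y|^2}=1/n_j$ on its support, and so $\Lambda_jy=y$.

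\begin{lemma}\label{lem:model}
Let $m\leq n_j^2$, let $z_1,\ldots,z_m\in c_{00}$, and let $y_1,\ldots,y_m\in H_{j+1}$ be pairwise orthogonal with $\|Q_{j+1}z_l-y_l\|\leq\eps_{j+1}\|y_l\|$. If $y=\Lambda_j\sum_ly_l$ is $n_j$-balanced, then
\[
\Bigl\|Q_i\sum_lz_l-y\Bigr\|\leq\eps_i\|y\|,\qquad1\leq i\leq j.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Qadditive} and orthogonality,
\[
\Bigl\|Q_{j+1}\sum_lz_l-\sum_ly_l\Bigr\|\leq3\eps_{j+1}\sum_l\|y_l\|\leq3n_j\eps_{j+1}\Bigl\|\sum_ly_l\Bigr\|.
\]
So \eqref{eq:propagate} gives the assertion for $i=j$. For $i<j$ we have $y\in H_{i+1}$ and $\Lambda_iy=y$, and \eqref{eq:propagate} leads from $i+1$ to $i$.
\end{proof}

The next lemma produces, from any block sequence, arbitrarily many vectors with approximately the same colour distribution, and with all the colours large.

\begin{lemma}\label{lem:colours}
Let $(x_i)$ be a seminormalized block sequence in $X$, let $E\subset\mathbb N$ be infinite, and let $j\geq1$. There are an infinite set $E'\subset E$, a number $\kappa>0$ and a finitely supported probability measure $\nu$ on $\{j,j+1,\ldots\}$ with the following property. If $F\subset E'$ has $n_j$ elements and $z=\kappa\sum_{i\in F}x_i$, then there is a unit vector $y\in H_j$, lying over $z$ and with colour distribution $\nu$, such that
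\[
\|Q_kz-y\|\leq\eps_k,\qquad1\leq k\leq j.
\]
\end{lemma}

\begin{proof}
Let $w_i=Q_{j+1}x_i$, and let $\nu_i$ be its colour distribution. By \eqref{eq:size} and \eqref{eq:equiv}, the norms $\|w_i\|$ are bounded and bounded away from zero. After shrinking $E$, we may assume that along $E$ we have $\|w_i\|^2\to b>0$ and $\nu_i(\gamma)\to\nu_\infty(\gamma)$ for every colour $\gamma$. A negative colour occurs in at most one $w_i$, so $\nu_\infty$ is supported in $\{j+1,j+2,\ldots\}$. Let
\[
e=b-\sum_\gamma\nu_\infty(\gamma)\geq0
\]
be the mass lost in the limit. Fix a small $\zeta>0$, and a finite set $\Gamma\subset\supp\nu_\infty$ whose complement has $\nu_\infty$-measure less than $\zeta$.

We select the elements of $E'$ one at a time. Let $\Gamma'$ be the finite set consisting of $\Gamma$ and of all colours of the vectors $w_i$ selected so far. For the next index $i$ put $\Gamma_i=\supp\nu_i\setminus\Gamma'$. As $i\to\infty$ in $E$, $\nu_i(\Gamma_i)$ tends to $b-\nu_\infty(\Gamma')\in[e,e+\zeta)$. So we can choose $i$ such that
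\[
\sum_{\gamma\in\Gamma}|\nu_i(\gamma)-\nu_\infty(\gamma)|<\zeta,\qquad\nu_i(\Gamma'\setminus\Gamma)<\zeta,\qquad|\nu_i(\Gamma_i)-e|<\zeta.
\]
We also require that $\nu_i(\gamma)>0$ for $\gamma\in\Gamma$, and that $\nu_i(\Gamma_i)>0$ if $e>0$. The sets $\Gamma_i$, $i\in E'$, are disjoint from each other and from $\Gamma$.

Let $y_i'$ be the restriction of $w_i$ to the colours in $\Gamma$, rescaled on each colour so that its colour distribution is $\nu_\infty|_\Gamma$. Let $y_i''$ be the restriction of $w_i$ to the colours in $\Gamma_i$, rescaled so that $\|y_i''\|^2=e$. All scaling factors are taken nonnegative. Put $y_i=y_i'+y_i''$. Since $(\sqrt s-\sqrt t)^2\leq|s-t|$, we have $\|w_i-y_i\|^2<3\zeta$. Also $\|y_i\|^2=\nu_\infty(\Gamma)+e>b-\zeta$. If $\zeta$ was chosen small enough, it follows that $\|w_i-y_i\|\leq\eps_{j+1}\|y_i\|$.

Let $F\subset E'$ have $n_j$ elements. The vectors $y_i$, $i\in F$, have equal norms and successive positions. So each of them fills one of the $n_j$ quantile intervals of $u=|\sum_{i\in F}y_i|^2$. Consequently $\lambda_u=1/n_j$ on the colours in $\Gamma$, and $\lambda_u=1$ on the colours in the sets $\Gamma_i$. Hence
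\[
\Lambda_j\sum_{i\in F}y_i=\sum_{i\in F}\bigl(y_i'+M_jV_jy_i''\bigr).
\]
All summands on the right have the same colour distribution, namely $\nu_\infty|_\Gamma$ together with the mass $M_j^2e$ at the colour $j$. So the sum is $n_j$-balanced, and its colour distribution does not depend on $F$. Let $1/\kappa$ be its norm, let $y$ be $\kappa$ times the sum, and apply Lemma \ref{lem:model}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
By \eqref{eq:qUMD} and \eqref{eq:equiv}, the transforms of $c_{00}$-valued Paley--Walsh martingales are bounded in the norm of $X$ with the constant $\rho^2(p^*-1)$. This gives (i) by density. Property (ii) follows from \eqref{eq:size} and the definition of the norm.

Let us prove (iii). Put $m=n_k$. Apply Lemma \ref{lem:colours} $m$ times, with indices $k<j_1<\cdots<j_m$, each time inside the infinite set obtained before. We get numbers $\kappa_r$ and probability measures $\nu^{(r)}$, $1\leq r\leq m$. We choose $j_{r+1}>\max\supp\nu^{(r)}$, so that these measures have disjoint supports. Let $E$ be the last infinite set.

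Choose two families $(F_{r,l})_{r,l\leq m}$ and $(F'_{r,l})_{r,l\leq m}$ of subsets of $E$, where $F_{r,l}$ and $F_{r,l}'$ have $n_{j_r}$ elements. The sets $F_{r,l}$ are to be successive in the lexicographic order of $(r,l)$, and the sets $F_{r,l}'$ in the lexicographic order of $(l,r)$. Put
\[
v=\sum_{r,l}\kappa_r\sum_{i\in F_{r,l}}x_i,\qquad v'=\sum_{r,l}\kappa_r\sum_{i\in F'_{r,l}}x_i.
\]
The coefficient sequences of $v$ and $v'$ with respect to $(x_i)$ are permutations of each other. Let $y_{r,l},y'_{r,l}\in H_{k+1}$ be the unit vectors which Lemma \ref{lem:colours} attaches to $F_{r,l}$ and $F_{r,l}'$. They are within $\eps_{k+1}$ of the images under $Q_{k+1}$ of the corresponding summands. Both $y=\sum y_{r,l}$ and $y'=\sum y'_{r,l}$ have norm $m$.

The $r$-th of the $m$ quantile intervals of $|y|^2$ carries $y_{r,1},\ldots,y_{r,m}$. So every colour of $y$ is confined to one quantile interval, and $\Lambda_ky=M_kV_ky$. This vector has a single colour, and is therefore $m$-balanced. The $l$-th quantile interval of $|y'|^2$ carries $y'_{1,l},\ldots,y'_{m,l}$, and so it has the colour distribution $\sum_r\nu^{(r)}$ for every $l$. Thus $y'$ is $m$-balanced, and $\Lambda_ky'=y'$. Lemma \ref{lem:model} now gives
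\[
q(v)\geq(1-\eps_1)M_km,\qquad q(v')\leq(1+\eps_1)m.
\]
By \eqref{eq:equiv} we conclude that $\|v\|_X\geq\rho^{-2}M_k\|v'\|_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:introexample}]
Take $M_j=j$ in Theorem \ref{thm:example}. A symmetric basic sequence in $X$ would be seminormalized, and weakly null because $X$ is reflexive. By the Bessaga--Pe\l czy\'nski selection principle, one of its subsequences would be equivalent to a seminormalized block sequence. That block sequence would be uniformly equivalent to its permutations, which contradicts (iii).
\end{proof}

\section{Distortion and symmetric bases}\label{sec:further}

\subsection{Distortion of Hilbert space}
Odell and Schlumprecht \cite{OS} proved that $\ell^2$ is arbitrarily distortable. Their result was not used above, and Theorem \ref{thm:example} shows that the distorting norms can be chosen with almost optimal UMD constants.

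\begin{cor}
For all $M\geq1$ and $\eps\in(0,\frac12]$ there is an equivalent norm $\|\cdot\|_X$ on $\ell^2$ with $\beta_{2,X}\leq1+\eps$, such that every subspace contains vectors $x,y$ with $\|x\|_{\ell^2}=\|y\|_{\ell^2}=1$ and $\|x\|_X\geq M\|y\|_X$.
\end{cor}

\begin{proof}
Take $M_1=2(1+\eps)M$ and $M_j=1$ for $j\geq2$. The norm of $X$ is equivalent to that of $\ell^2$ by (ii). Apply (iii) with $k=1$ to a block sequence normalized in $\ell^2$. The two resulting vectors have the same $\ell^2$-norm, and the ratio of their norms in $X$ is at least $2M$. Every subspace contains an arbitrarily small perturbation of such a block sequence.
\end{proof}

\subsection{A space with a symmetric basis}
A symmetric basis does not restore the copies of $\ell^r$. To see this we use the interpolation method of Davis, as Figiel and Johnson did in \cite{FJ}. We also need the following theorem of Rubio de Francia \cite{RdF}: if $X$ is a UMD Banach function space and $B$ is a UMD space, then the space $X(B)$ of $B$-valued functions whose norm belongs to $X$ is UMD.

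\begin{cor}
There is a UMD space with a symmetric basis which contains no isomorphic copy of any $\ell^r$.
\end{cor}

\begin{proof}
Let $X$ be the space constructed for Theorem \ref{thm:introexample}. For $k\geq1$ let $E_k$ be $\ell^4$ with the equivalent norm
\[
\|x\|_{E_k}=\inf\bigl\{2^{-k}\|y\|_{\ell^2}+2^k\|z\|_{\ell^4}:\ x=y+z\bigr\}.
\]
Each $E_k$ is isometric to a quotient of $B=\ell^2\oplus_1\ell^4$. So the sum $Z=(\bigoplus_kE_k)_X$ is a quotient of $X(B)$, and is UMD. Since $\|x\|_{E_k}\leq2^{-k}\|x\|_{\ell^2}$, the map $x\mapsto(x,x,\ldots)$ sends $c_{00}$ into $Z$. Let $Y$ be the closure of its range. Then $Y$ is UMD, and the unit vectors form a symmetric basis of $Y$.

If $A\subset\mathbb N$ has $m$ elements, then by H\"older's inequality
\[
\sum_{i\in A}|x(i)|\leq\max\{2^km^{1/2},2^{-k}m^{3/4}\}\,\|x\|_{E_k}.
\]
Choose $k\geq1$ with $m^{1/8}\leq2^k\leq2m^{1/8}$. It follows that the $m$-th largest modulus of an entry of $x$ is at most $2m^{-3/8}\|x\|_Y$. Thus the inclusion $Y\to\ell^4$ factors through $\ell^3$, and is strictly singular.

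Every subspace of $Y$ therefore contains a normalized sequence $(y_i)$ with $\|y_i\|_{E_k}\to0$ for each $k$. A subsequence is a small perturbation in $Z$ of vectors with successive finite supports in $k$, so it is equivalent to a block sequence in $X$. Hence every subspace of $Y$ has a further subspace which embeds into $X$. Every subspace of $\ell^r$, $1\leq r<\infty$, contains $\ell^r$. So a copy of $\ell^r$ in $Y$ would give one in $X$, which is impossible.
\end{proof}

\begin{remark}
Our construction loses a factor $1+\eps$ in the UMD constant. We do not know whether the exact equality $\beta_{p,X}=p^*-1$ for some $p\neq2$ forces an infinite dimensional space $X$ to contain some $\ell^r$.
\end{remark}

\end{document}
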